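\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Quasiregular ellipticity and nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated torsion-free group is the fundamental group of an open quasiregularly elliptic $n$-manifold if and only if it has polynomial growth of order at most $n-1$. This is a sharp converse to the growth theorems of Varopoulos and Pankka--Rajala. It shows that neither the virtual commutativity of the fundamental group nor the embedding of the de Rham algebra into an exterior algebra extends from closed to open manifolds. As an application, we embed snowflakes of non-abelian Carnot groups into Euclidean spaces of every dimension exceeding their Hausdorff dimension.
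\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and let $N$ be a connected, oriented Riemannian $n$-manifold without boundary. We call a continuous map $f\in W^{1,n}_\loc(\R^n,N)$ \emph{$K$-quasiregular} when $\|Df\|^n\le KJ_f$ almost everywhere, and we call $N$ \emph{quasiregularly elliptic} when it receives a non-constant quasiregular map from $\R^n$. The word \emph{open} means non-compact. Completeness is not assumed.

The oldest general obstruction to quasiregular ellipticity is due to Varopoulos \cite[Theorem X.5.1]{VSC} for closed manifolds and to Pankka and Rajala \cite[Theorem 1.3]{PR} for open ones: \emph{If $N$ is quasiregularly elliptic, then every finitely generated subgroup of $\pi_1(N)$ has polynomial growth of order at most $n$.} Such subgroups are virtually nilpotent \cite{Gr81}.

For closed manifolds, cohomology gives much more. Following the dimension bound of Prywes \cite{Pr}, Heikkil\"a and Pankka \cite{HP} embedded $H^*_\dR(N)$ into $\bigwedge^*\R^n$, and Heikkil\"a \cite{He} extended their theorem to quasiregular curves. From the embedding, Manin and Prywes \cite{MP} deduced: \emph{A closed quasiregularly elliptic manifold has a virtually abelian fundamental group.} This answers a question of Gromov \cite[Question 2.44]{GrMS}; see \cite{LDP,LP} for earlier special cases. These arguments need a closed target. For open manifolds, the growth bound leaves room for nilpotent groups of step up to about $\sqrt n$, as is observed in \cite{MP}.

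In this paper, we determine which of these groups occur in each dimension.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\Gamma$ be a finitely generated torsion-free group. Then $\Gamma$ is the fundamental group of an open quasiregularly elliptic $n$-manifold if and only if $\Gamma$ has polynomial growth of order at most $n-1$. In this case the manifold can be chosen so that its universal cover is bi-Lipschitz homeomorphic to $\R^n$.
\end{theorem}

Together with the closed case, this classifies all finitely generated fundamental groups up to finite index.

\begin{corollary}\label{cor:all}
Let $n\ge 2$. A finitely generated group has a subgroup of finite index which is the fundamental group of a quasiregularly elliptic $n$-manifold if and only if it has polynomial growth of order at most $n-1$ or is virtually $\Z^n$.
\end{corollary}

\subsection*{Examples of ellipticity}

The integral Heisenberg group has growth of order $4$. It is therefore the fundamental group of a quasiregularly elliptic $n$-manifold exactly when $n\ge5$. More generally, we have the following.

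\begin{corollary}\label{cor:examples}
Let $s\ge2$. There is a quasiregularly elliptic $n$-manifold $N$ whose fundamental group is finitely generated, torsion-free, and nilpotent of step $s$ if and only if $n\ge 2+s(s+1)/2$. One may choose $N$ so that $H^*_\dR(N)$ does not embed as a graded algebra into $\bigwedge^*\R^k$ for any $k$.
\end{corollary}

\subsection*{Parametrization of nilpotent cusps}

Let $G$ be a simply connected nilpotent Lie group of dimension $\ell$, and let $\fg=\fg_1\supset\fg_2\supset\cdots$ be the lower central series of its Lie algebra. Choose a basis $X_1,\dots,X_\ell$ and integers $w_i\ge1$ so that each $\fg_j$ is spanned by the $X_i$ with $w_i\ge j$. Let $\theta_1,\dots,\theta_\ell$ be the dual left-invariant forms and put $Q=\sum_i w_i$. By the Bass--Guivarc'h formula \cite{Ba}, $Q$ is the order of growth of every lattice in $G$. For $\alpha>1$, consider the complete $G$-invariant metric
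\[
\gamma_\alpha=|dy|^2+\sum_{i=1}^\ell(1+|y|^2)^{1-\alpha w_i}\,\theta_i^2
\qquad\text{on } G\times\R^m .
\]
The existence part of Theorem~\ref{thm:main} rests on the next statement.

\begin{theorem}\label{thm:param}
Suppose that $G$ is non-abelian, $n>Q$, and $1<\alpha<n/Q$. Then $(G\times\R^{n-\ell},\gamma_\alpha)$ is bi-Lipschitz homeomorphic to $\R^n$.
\end{theorem}

In particular, $G$ acts freely and properly on $\R^{Q+1}$ by uniformly bi-Lipschitz maps. We also obtain a version of Assouad's embedding theorem \cite{As} with a sharp dimension threshold.

\begin{corollary}\label{cor:snow}
Let $(G,d_c)$ be a non-abelian Carnot group of Hausdorff dimension $Q$ and let $0<\beta<1$. Then $(G,d_c^\beta)$ admits a bi-Lipschitz embedding into $\R^n$ for every $n>Q/\beta$.
\end{corollary}

The space $(G,d_c^\beta)$ has Hausdorff dimension $Q/\beta$, so no embedding exists for $n<Q/\beta$. For the first Heisenberg group and $4/5<\beta<1$, the target is $\R^5$.

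Several earlier works are close to these statements. Warped metrics like $\gamma_\alpha$ were used by Wei \cite{We} to realize nilpotent groups in positive Ricci curvature. For abelian groups, related parametrizations of Grushin spaces are due to Wu \cite{Wu}; see also \cite{RV}. Uniformly quasiconformal groups built from snowflakes go back to Tukia \cite{Tu} and were developed further by Mayer \cite{Ma}. To our recollection Mayer also considered the Heisenberg group, and we do not claim that the bare existence of nilpotent actions in large dimensions is new. Naor and Neiman \cite{NN}, Tao \cite{Ta}, and Ryoo \cite{Ry} embed snowflakes in large dimensions that stay bounded as $\beta\to1$, with distortion estimates which we do not pursue. The point of Theorem~\ref{thm:param} is that it reaches dimension $Q+1$ for every $G$.

\subsection*{Groups of maximal growth}

The other half of Theorem~\ref{thm:main} lowers the exponent of Pankka and Rajala by one.

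\begin{theorem}\label{thm:growth}
If $N$ is an open quasiregularly elliptic $n$-manifold, then every finitely generated subgroup of $\pi_1(N)$ has polynomial growth of order at most $n-1$.
\end{theorem}

\begin{remark}
Groups with torsion are classified here only up to finite index. Infinitely generated groups are not classified.
\end{remark}

\subsection*{Idea of the proof}

To prove Theorem~\ref{thm:param}, we start with a wide tube around $G\times\{0\}$, where $\gamma_\alpha$ is almost flat, and pass to thinner and thinner tubes. When the radius decreases by a factor $r$, the direction $X_i$ has to become longer by the factor $r^{1-\alpha w_i}$. A curve can be coiled in an $m$-dimensional normal disc with spacing $\delta$ so that its length grows by the factor $\delta^{-m}$. Coiling all directions thus reduces the radius by $r^{(\alpha Q-\ell)/m}$. This leaves room to spare precisely when $\alpha Q<\ell+m$.

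There are two difficulties. First, the forms $\theta_i$ need not be closed, so the coils have no global phase. We glue local coils by taking maxima of triangle waves, and then separate the turns by a monotone change of variable. Second, each coiling loses a constant in the distortion. We spend the spare room on the spirals of Nash \cite{Na}, which return the distortion to a universal value.

For Theorem~\ref{thm:growth}, growth of order $n$ gives a reverse H\"older inequality on the preimage of a compact set. We combine Rickman's Hunting Lemma with a weak limit of normalized measures, as in \cite{Pr,HP,He}, to find balls in which this preimage is almost dense. An end of $N$ forces it to have large holes.

\subsection*{Organization of the article}

Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from Theorems~\ref{thm:param} and~\ref{thm:growth}. Section~\ref{sec:prelim} introduces zooms of tubes, and Section~\ref{sec:zooms} constructs the two zooms that we need. Theorems~\ref{thm:param} and~\ref{thm:growth} are proved in Sections~\ref{sec:param} and~\ref{sec:growth}. The corollaries are proved in Section~\ref{sec:examples}.

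\section{Reduction of Theorem~\ref{thm:main} to Theorems~\ref{thm:param} and~\ref{thm:growth}}\label{sec:reduction}

We use the following standard fact; see \cite[Chapter 3]{De}. \emph{A finitely generated, torsion-free, virtually nilpotent group $\Gamma$ embeds in $G\rtimes F$, where $G$ is a simply connected nilpotent Lie group and $F\subset\operatorname{Aut}(G)$ is finite, so that $\Gamma\cap G$ is a lattice and $\Gamma$ acts freely and properly on $G$.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Theorem~\ref{thm:growth}. Suppose that $\Gamma$ has growth of order $Q\le n-1$. By Gromov's theorem, $\Gamma$ is virtually nilpotent. Take $G$ and $F$ as above and put $m=n-\dim G\ge1$.

Fix an $F$-invariant inner product on $\fg$. Let $X_1,\dots,X_\ell$ be the union of orthonormal bases of the orthogonal complements of $\fg_{j+1}$ in $\fg_j$. These complements are $F$-invariant, so $G\rtimes F$ preserves $\gamma_\alpha$. Give $W=G\times\R^m$ the metric $\gamma_\alpha$ with $1<\alpha<n/Q$ if $G$ is non-abelian, and the flat product metric if $G$ is abelian.

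Let an element of $\Gamma$ act on $\R^m$ by a fixed reflection if it reverses the orientation of $G$, and trivially otherwise. Then $\Gamma$ acts on $W$ freely, properly, and by orientation-preserving isometries. The quotient $N$ is an open oriented $n$-manifold with $\pi_1(N)=\Gamma$. There is an orientation-preserving bi-Lipschitz homeomorphism $\R^n\to W$, by Theorem~\ref{thm:param} in the non-abelian case. Its composition with $W\to N$ is non-constant and quasiregular.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:param}, $G$ is as in Theorem~\ref{thm:param} and $m=n-\ell$. Since $Q>\ell$, we have $m\ge2$. The letter $C$ denotes constants depending only on $n$, unless other parameters are displayed.

We identify the tangent spaces of $G\times\R^m$ with $\fg\oplus\R^m$ by left translation. A Riemannian metric is then a function whose values are quadratic forms, and the differential of a map is a function whose values are linear maps. Derivatives of such functions are taken along left-invariant unit vector fields.

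\subsection*{Almost abelian metrics}

For a left-invariant metric $g$ on $G$, put
\[
\kappa(g)=\max\{|[Y,Z]|_g: |Y|_g\le1,\ |Z|_g\le1\}.
\]
Then $\kappa(a^2g)=\kappa(g)/a$. For $p\in G$, let $x_p(q)=\log(p^{-1}q)$. This is a global chart with values in the Euclidean space $(\fg,g)$. By the Baker--Campbell--Hausdorff formula, a left-invariant field $Y$ is given in this chart by a polynomial $Y+\frac12[x,Y]+\cdots$ with at most $\ell$ terms. This has the following immediate consequence.

\begin{lemma}\label{lem:flat}
There is $N_0=N_0(\ell)$ with the following property. Let $R\ge1$ and $0<\varepsilon\le1/2$. If $\kappa(g)$ is small enough in terms of $R,\varepsilon,\ell$, then on each ball $B_g(p,10R)$ the chart $x_p$ is $2$-bi-Lipschitz and
\[
|Yx_p-Y|_g\le\varepsilon|Y|_g\quad\text{for }Y\in\fg .
\]
Moreover, each such ball contains at most $N_0$ points of any $R$-separated set.
\end{lemma}

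Let $\kappa_0\le1$ be a threshold for $R=1$ and $\varepsilon=1/2$. If $\kappa(g)\le\kappa_0$, the derivatives of all orders of the charts are bounded on these balls independently of $g$ and $p$. Hence convolution obeys the usual estimates: smoothing an $L$-Lipschitz function at a scale $s\le1$ changes it by at most $CLs$, and the $k$th derivatives of the result are at most $C(k)Ls^{1-k}$ for $k\ge1$.

\subsection*{Zooms of tubes}

Write $\hat g=g+|dy|^2$ and $\sigma_r(p,y)=(p,ry)$. For $L\ge1$, let $\cM(g,L)$ be the set of smooth Riemannian metrics $e$ on the tube $G\times B^m(0,1)$ such that
\[
L^{-1}\hat g\le e\le L\hat g\qquad\text{and}\qquad|\nabla e|_{\hat g}\le L .
\]
For left-invariant metrics $g,g'$ and $0<r\le1/2$, we write
\[
(g,L)\xrightarrow{\ r,\,M\ }(g',L')
\]
and speak of a \emph{zoom} if the following holds. For every $e\in\cM(g,L)$ there is a diffeomorphism $\Psi$ of $G\times\R^m$ which is the identity for $|y|\ge1/2$, is $M$-bi-Lipschitz for $\hat g$, and satisfies
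\[
r^{-2}(\Psi\circ\sigma_r)^*e\in\cM(g',L').
\]

\begin{lemma}\label{lem:compose}
Zooms $(g,L)\xrightarrow{r,M}(g',L')$ and $(g',L')\xrightarrow{r',M'}(g'',L'')$ compose to a zoom $(g,L)\xrightarrow{rr',M''}(g'',L'')$. Here $M''$ depends only on $M,M',r$, and the bi-Lipschitz constant between $g$ and $g'$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the map for $e$ and let $\Psi'$ be the map for $r^{-2}(\Psi\circ\sigma_r)^*e$. Use $\Psi\circ\sigma_r\circ\Psi'\circ\sigma_r^{-1}$.
\end{proof}

Fix a smooth function $\zeta\colon\R^m\to[0,1]$ supported in $B^m(0,1/2)$, with $\zeta=1$ on $B^m(0,1/8)$ and $|\nabla\zeta|\le4$. For a smooth map $\nu\colon G\to\R^m$ with $|\nu|\le1/16$, the formula
\[
\tau_\nu(p,y)=(p,\,y+\zeta(y)\nu(p))
\]
defines a diffeomorphism. It takes $G\times\{0\}$ to the graph of $\nu$.

\section{Two zooms and their properties}\label{sec:zooms}

\subsection*{Stretching one direction}

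Given $X\in\fg$, we write $p^t=p\exp(tX)$. We first construct a map which spreads long segments of the orbits $t\mapsto p^t$ evenly over the normal disc.

\begin{lemma}\label{lem:coil}
There is $C_1=C_1(n)\ge1$ with the following property. Let $0<\delta\le1/8$ and $T=\delta^{1-m}$. Suppose that $\kappa(g)$ is small enough in terms of $\delta$ and $n$, and let $|X|_g=1$. Then there is a smooth map $\nu\colon G\to\R^m$ with $|\nu|\le1/16$, $|\nabla\nu|\le C$, $|\nabla^2\nu|\le C/\delta$, and
\begin{equation}\label{eq:occupation}
\bigl|\{t\in[-T,0]:|\nu(p^t)-z|\le2\delta\}\bigr|\le C_1\delta
\end{equation}
for all $p\in G$ and $z\in\R^m$.
\end{lemma}

\begin{proof}
Let $R=T/\delta$ and let $\{p_j\}$ be a maximal $R$-separated set. Put $h_j=g(x_{p_j},X)$. By Lemma~\ref{lem:flat}, we may assume that $|\nabla h_j|\le2$ and $|Xh_j-1|\le\delta/T$ on $B(p_j,10R)$. Let $\Delta(t)=\operatorname{dist}(t,2\Z)$. For $i=1,\dots,m$, define
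\[
\nu_i(p)=\max\Bigl\{\Delta\bigl(\delta^{i-1}h_j(p)\bigr)-\frac{d(p,p_j)}R\ :\ d(p,p_j)<3R\Bigr\}.
\]
Some $p_j$ is at distance less than $R$ from $p$, and its term exceeds $-1$. Terms with $d(p,p_j)\ge2R$ are at most $-1$, so they never attain the maximum. Thus $\nu_i$ is $3$-Lipschitz and $|\nu_i|\le1$. Let $\nu$ be the smoothing of $(16m)^{-1}(\nu_1,\dots,\nu_m)$ at scale $\delta$. The bounds on $\nu$ and its derivatives follow.

Fix $p$ and $z$. For $|t|\le T$, an index $j$ attaining one of the maxima at $p^t$ satisfies $d(p,p_j)<3R$. There are at most $N_0$ such indices, and for each of them
\[
|h_j(p^t)-h_j(p)-t|\le\delta,\qquad |d(p^t,p_j)-d(p,p_j)|/R\le\delta .
\]
The set in \eqref{eq:occupation} is therefore covered by at most $N_0^m$ sets of the form
\[
E=\bigl\{t\in[-T,0]:|\Delta(\delta^{i-1}(t+s_i))-c_i|\le C\delta\ \text{ for }i=1,\dots,m\bigr\},
\]
where $s_i,c_i\in\R$.

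On an interval of length $\delta^{1-i}$, the $i$th function has at most two linear pieces, with slopes $\pm\delta^{i-1}$. The points of this interval satisfying the $i$th condition are thus covered by $C$ intervals of length $\delta^{2-i}$. Apply this for $i=m,m-1,\dots,1$ in turn, starting from $[-T,0]$. We find that $E$ is covered by $C$ intervals of length $\delta$.
\end{proof}

In the next proposition it is essential that $L'$ does not depend on $\delta$.

\begin{proposition}\label{prop:stretch}
For each $L\ge1$ there is $L'=L'(L,n)$ with the following property. Let $0<\delta\le1/8$, and let $g'$ be a left-invariant metric with $\kappa(g')$ small enough in terms of $\delta$ and $n$. Let $|X|_{g'}=1$. Let $g$ be obtained from $g'$ by multiplying the length of $X$ by $\delta^m$ and keeping $X^\perp$ unchanged and orthogonal to $X$. Then
\[
(g,L)\xrightarrow{\ \delta,\,M\ }(\delta^{-2}g',L'),\qquad M=M(\delta,n).
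\]
\end{proposition}

\begin{proof}
Norms and derivatives refer to $\hat g'$. Put $V=\delta^{-m}$, $T=V\delta$, and $\eta=1/(2C_1)$. Let $\nu$ be given by Lemma~\ref{lem:coil} for $g'$. Fix a smooth function $\chi\colon\R^m\to[0,1]$ which equals $1$ on the unit ball and is supported in $B^m(0,2)$. Define
\[
b(p,z)=\chi\Bigl(\frac{\nu(p)-z}\delta\Bigr),\qquad
s(p,z)=\eta V\int_{-T}^0\Bigl(1+\frac tT\Bigr)b(p^t,z)\,dt .
\]
Integration by parts gives
\[
Xs=\eta V\Bigl(b-\frac1T\int_{-T}^0b(p^t,z)\,dt\Bigr).
\]
By \eqref{eq:occupation}, the average in this formula is at most $C_1/V$. Hence
\begin{equation}\label{eq:Xs}
0\le s\le T/2,\qquad \tfrac12+\eta Vb\le1+Xs\le1+\eta V .
\end{equation}

For $k=1,2$, the $k$th derivatives of $b$ are at most $C\delta^{-k}$, and they vanish unless $|\nu(p)-z|\le2\delta$. The derivative of $p\mapsto b(p^t,z)$ along $Y\in\fg$ is the derivative of $b$ at $(p^t,z)$ along $\Ad_{\exp(-tX)}Y$. We may assume that $\|\Ad_{\exp(tX)}\|\le2$ for $|t|\le T$. Another application of \eqref{eq:occupation} gives
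\begin{equation}\label{eq:ds}
|\nabla s|\le CV,\qquad|\nabla^2s|\le CV/\delta .
\end{equation}

Consider the map
\[
\Theta(p,z)=\bigl(p\exp(s(p,z)X),\,z\bigr).
\]
It is the identity for $|z|\ge1/2$. For fixed $z$, it acts on each orbit of $X$ as an increasing map with bounded displacement, by \eqref{eq:Xs}. So $\Theta$ is bijective. Its differential is
\[
(Y,v)\mapsto\bigl(\Ad_{\exp(-sX)}Y+ds(Y,v)X,\ v\bigr).
\]
Write $Y=Y^\perp+\lambda X$, and identify $(\fg,g)$ isometrically with $(\fg,g')$ by the map which fixes $X^\perp$ and sends $X$ to $X/V$. Using this identification in the target, the differential becomes the triangular map
\begin{equation}\label{eq:triangular}
(Y,v)\mapsto\Bigl(Y^\perp+\frac{(1+Xs)\lambda+ds(Y^\perp,v)}{V}\,X,\ v\Bigr)
\end{equation}
plus an error coming from $\Ad_{\exp(-sX)}-\mathrm{id}$. The error and its first derivatives are at most $C\kappa(g')V$. We choose $\kappa(g')$ so small that the error is negligible in what follows.

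By \eqref{eq:Xs} and \eqref{eq:ds}, the entries of \eqref{eq:triangular} are at most $C$ and their derivatives are at most $C/\delta$. The only diagonal entry that may differ from $1$ is $(1+Xs)/V$. It is at least $1/(2V)$ everywhere, and it is at least $\eta$ where $|\nu(p)-z|\le\delta$. Thus $\Theta$ is a diffeomorphism, and $\Psi=\Theta\circ\tau_\nu$ is $M(\delta,n)$-bi-Lipschitz for $\hat g$.

The map $\tau_\nu$ is $C$-bi-Lipschitz for $\hat g'$, has second derivatives at most $C/\delta$, and takes $\{|y|<\delta\}$ onto $\{|\nu(p)-z|<\delta\}$. Consequently, on $\{|y|<\delta\}$ the differential of $\Psi$, viewed as a map from $\hat g'$ to $\hat g$, satisfies
\[
\|D\Psi\|+\|(D\Psi)^{-1}\|\le C,\qquad|\nabla D\Psi|\le C/\delta .
\]
For $e\in\cM(g,L)$, the metric $\Psi^*e$ is then comparable to $\hat g'$ on this set with constant $C(L)$, and its derivatives are at most $C(L)/\delta$. Rescaling by $\delta$ gives $\delta^{-2}(\Psi\circ\sigma_\delta)^*e\in\cM(\delta^{-2}g',L')$.
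\end{proof}

\subsection*{Restoring the distortion}

The second zoom is a uniform version of the spiral construction in \cite{Na}. Its output constant does not depend on its input constant.

\begin{proposition}\label{prop:restore}
There is $L_0=L_0(n)$ with the following property. For each $L\ge1$ there are positive constants $A,M,\rho_0$, depending only on $L$ and $n$, such that
\[
(g,L)\xrightarrow{\ \rho,\,M\ }\bigl((A/\rho)^2g,L_0\bigr)
\]
whenever $\kappa(g)\le\kappa_0$ and $0<\rho\le\rho_0$.
\end{proposition}

\begin{proof}
Call an object \emph{controlled} if its derivatives of each order, measured in $\hat g$, are bounded by constants depending only on $L$, $n$, and the order. For metrics we also require such a comparison with $\hat g$, and for diffeomorphisms such bounds on the inverse. All diffeomorphisms below are the identity for $|y|\ge1/2$.

Let $e\in\cM(g,L)$. By smoothing, there is a controlled metric $\tilde e$ on $G\times B^m(0,3/4)$ with $\tilde e/2\le e\le2\tilde e$. For a metric $h$ on this tube, let $h_G$ be the metric induced on $G\times\{0\}$. We use two operations on controlled metrics.

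\emph{Normalization.} At $(p,0)$, the $h$-orthogonal complement of $\fg$ is the graph of a linear map $S(p)\colon\R^m\to\fg$. Let $P(p)$ be the positive definite matrix of the quadratic form $v\mapsto|(S(p)v,v)|_h^2$. Let $\Psi_1$ and $\Psi_2$ be the time-one flows of the controlled vector fields
\[
\zeta(y)\bigl(S(p)y,\,0\bigr)\qquad\text{and}\qquad\zeta(y)\bigl(0,\,-\tfrac12(\log P(p))y\bigr).
\]
The composition $\Psi_1\circ\Psi_2$ is controlled and fixes $G\times\{0\}$ pointwise. Its differential there is $(Y,v)\mapsto(Y+SP^{-1/2}v,P^{-1/2}v)$. It therefore pulls $h$ back to a controlled metric which equals $h_G+|dy|^2$ along $G\times\{0\}$.

\emph{Twisting.} Let $\{p_j\}$ be a maximal $1$-separated set. Choose controlled functions $0\le\chi_j\le1$ which equal $1$ on $B(p_j,1)$ and are supported in $B(p_j,2)$. Color the indices with $N_0$ colors so that the balls $B(p_j,2)$ of each color are disjoint. Let $x_j^1,\dots,x_j^\ell$ be the components of $x_{p_j}$ in an orthonormal basis. Put $A^2=8L$.

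Given a color $c$, an index $i$, and $\omega\ge1$, let
\[
\nu=\frac A\omega\sum_{j\in c}\chi_j\cdot\bigl(\cos\omega x_j^i,\ \sin\omega x_j^i,\ 0,\dots,0\bigr).
\]
This is possible because $m\ge2$. We have $|\nu|\le A/\omega$, $|d\nu|\le CA$, and
\[
|d\nu|^2=A^2\sum_{j\in c}\chi_j^2(dx_j^i)^2+\frac{A^2}{\omega^2}\sum_{j\in c}(d\chi_j)^2 .
\]
Suppose that $h$ is controlled and normalized. Its values at $(p,\nu(p))$ and $(p,0)$ differ by $O(1/\omega)$. Hence, for a sufficiently large $\omega$ depending only on $L$ and $n$, the metric $\tau_\nu^*h$ is controlled and
\[
(\tau_\nu^*h)_G=h_G+A^2\sum_{j\in c}\chi_j^2(dx_j^i)^2+E,\qquad |E|\le\frac{g}{\ell N_0}.
\]

Starting from $\tilde e$, normalize and twist once for each of the $\ell N_0$ pairs $(c,i)$, and normalize once more at the end. We obtain a controlled diffeomorphism $\Psi$ such that $h=\Psi^*\tilde e$ is normalized and
\[
h_G=\tilde e_G+A^2q+E',\qquad q=\sum_j\chi_j^2|dx_{p_j}|^2,\qquad |E'|\le g .
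\]
Since $g/4\le q\le4N_0g$ and $0\le\tilde e_G\le2Lg$, we have
\[
A^2g/8\le h_G\le(4N_0+1)A^2g .
\]
For $\rho_0$ small in terms of $L$ and $n$, the metric $h$ is within a factor $2$ of $h_G+|dy|^2$ on $\{|y|<\rho_0\}$. There $\Psi^*e$ is within the factor $L_0=32(4N_0+1)$ of $A^2g+|dy|^2$.

Finally, the first derivatives of $\Psi^*e$ are at most $C(L)$, because $|\nabla e|\le L$ and $\Psi$ is controlled. Rescaling by $\rho$ multiplies this bound by $\rho$. After decreasing $\rho_0$, we get $\rho^{-2}(\Psi\circ\sigma_\rho)^*e\in\cM((A/\rho)^2g,L_0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:param}}\label{sec:param}

We first combine the two zooms into a step which can be repeated indefinitely with the same constants.

\begin{lemma}\label{lem:step}
Let $1<\alpha<n/Q$. There are $0<r\le1/2$ and $a,M\ge1$ such that the metrics
\[
g_j=a^2\sum_{i=1}^\ell r^{2j\alpha w_i}\theta_i^2,\qquad j\ge0,
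\]
satisfy $\kappa(g_j)\le\kappa_0$ and $(g_j,L_0)\xrightarrow{r,M}(g_{j-1},L_0)$ for every $j\ge1$.
\end{lemma}

\begin{proof}
Starting from $L_0$, define $L_i=L'(L_{i-1},n)$ for $i=1,\dots,\ell$ by Proposition~\ref{prop:stretch}. Let $A$ and $\rho_0$ be given by Proposition~\ref{prop:restore} for $L=L_\ell$. For $r>0$, put
\[
V_i=\frac{r^{1-\alpha w_i}}A,\qquad\delta_i=V_i^{-1/m},\qquad
\rho=\frac r{\delta_1\cdots\delta_\ell}=A^{-\ell/m}\,r^{(n-\alpha Q)/m}.
\]
Since $\alpha>1$ and $\alpha Q<n$, all $\delta_i$ and $\rho$ tend to $0$ with $r$. Fix $r\le1/2$ so that $\delta_i\le1/8$ and $\rho\le\rho_0$.

Start from $(g_j,L_0)$. For $i=1,\dots,\ell$, apply Proposition~\ref{prop:stretch} in the direction $X_i$ with $\delta=\delta_i$. This multiplies the length of $X_i$ by $V_i$ and then all lengths by $1/\delta_i$. Afterwards apply Proposition~\ref{prop:restore} with the ratio $\rho$. The product of the ratios is $r$, and the length of $X_i$ has been multiplied by $V_iA/r=r^{-\alpha w_i}$. So we arrive at $(g_{j-1},L_0)$.

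It remains to arrange the smallness of $\kappa$ required by the propositions. The bracket $[X_b,X_c]$ involves only those $X_i$ for which $w_i\ge w_b+w_c$. Hence $\kappa(g_j)\le C(G)/a$ for all $j\ge0$. The intermediate metrics are comparable to $g_j$ with constants independent of $j$ and $a$. A sufficiently large $a$ therefore meets all the requirements, and Lemma~\ref{lem:compose} gives $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
The implicit constants below do not depend on $j$ or $k$. Fix $k\ge1$ and put $e_k=\hat g_k$. For $j=k,\dots,1$, Lemma~\ref{lem:step} gives $\Psi_j$ such that
\[
e_{j-1}:=r^{-2}(\Psi_j\circ\sigma_r)^*e_j\in\cM(g_{j-1},L_0).
\]
The map
\[
\Phi_k=(\Psi_k\circ\sigma_r)\circ\cdots\circ(\Psi_1\circ\sigma_r)
\]
is a diffeomorphism of $G\times B^m(0,r^{-k})$ onto $G\times B^m(0,1)$.

Let $1\le j\le k$. For points of the shell $r^{1-j}\le|y|<r^{-j}$, the factors $\Psi_1,\dots,\Psi_{j-1}$ in this composition act trivially. On this shell, therefore,
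\[
r^{-2k}\Phi_k^*e_k=r^{-2j}(\Psi_j\circ\sigma_{r^j})^*e_j\asymp r^{-2j}g_j+|dy|^2\asymp\gamma_\alpha .
\]
For $|y|<1$ we have $r^{-2k}\Phi_k^*e_k=e_0\asymp\gamma_\alpha$. Thus $r^{-2k}\Phi_k^*e_k\asymp\gamma_\alpha$ on the whole domain.

Let $o=(1_G,0)$ and $(p_k,y_k)=\Phi_k(o)$. Then $|y_k|<1/2$. Identify $\R^n$ isometrically with $(\fg,g_k)\oplus\R^m$, and define
\[
F_k(x,v)=\Phi_k^{-1}\bigl(p_k\exp(r^kx),\ y_k+r^kv\bigr)\quad\text{on }B^n(0,r^{-k}/2).
\]
By Lemma~\ref{lem:flat}, $F_k$ is a smooth embedding with $F_k(0)=o$, and $F_k^*\gamma_\alpha$ is comparable to the Euclidean metric uniformly in $k$.

The maps $F_k$ are uniformly Lipschitz. If $x,x'\in\R^n$ are fixed and $k$ is large, a shortest path from $F_k(x)$ to $F_k(x')$ lifts under $F_k$ to a path of comparable length starting at $x$. The lift ends at $x'$ by injectivity. So $|x-x'|\lesssim d(F_k(x),F_k(x'))$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a bi-Lipschitz embedding $F\colon\R^n\to(G\times\R^m,\gamma_\alpha)$. Its image is closed by completeness and open by invariance of domain. Hence $F$ is onto.
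\end{proof}

\section{Proof of Theorem~\ref{thm:growth}}\label{sec:growth}

Let $f\colon\R^n\to N$ be a non-constant $K$-quasiregular map into an open manifold, and suppose that the theorem fails for a subgroup $\Gamma$. By the theorems of Pankka--Rajala and Gromov and the Bass--Guivarc'h formula, balls of radius $R$ in $\Gamma$ have cardinality comparable to $R^n$. After passing to a cover, which is again open, we may assume that $\pi_1(N)=\Gamma$.

Choose a compact connected smooth domain $D\subset N$ which contains $f(0)$ in its interior and for which $\pi_1(D)\to\Gamma$ is onto. Its preimage $\tilde D$ in the universal cover is connected and unbounded. Let $\tilde f$ be a lift of $f$, and put
\[
S=f^{-1}(D),\qquad\mu(E)=\int_{E\cap S}J_f .
\]
The measure $\mu$ is non-zero. In this section, constants may depend on $f$ and $D$, but not on the balls under consideration.

\subsection*{Push-forwards and lifts}

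We recall two standard tools. Both are local, so they apply on manifolds and also to $\tilde f$.

For $\phi\in C_0^\infty(\R^n)$, the function $f_*\phi(y)=\sum_{f(x)=y}i(x,f)\phi(x)$, where $i(x,f)$ is the local index, is continuous, compactly supported, and in $W^{1,n}$. Almost everywhere its differential is $\sum_{f(x)=y}d\phi(x)\circ Df(x)^{-1}$; see \cite[Lemma 14.30]{HKM}. By the change of variables formula and H\"older's inequality, for $\phi\ge0$ and measurable $E$,
\begin{align}
\int_E|\nabla f_*\phi|&\le\int_{f^{-1}(E)}|\nabla\phi|\,\|Df\|^{n-1},\label{eq:push1}\\
\int_N\bigl|\nabla(f_*(\phi^n))^{1/n}\bigr|^n&\le K^{n-1}\int_{\R^n}|\nabla\phi|^n.\label{eq:pushn}
\end{align}

A path starting at $f(x)$ has a maximal lift starting at $x$, and a maximal lift which is not total is unbounded \cite[Section II.3]{Ri}. So maximal lifts of proper rays are always unbounded. Lifting proper rays in $\tilde D$ under $\tilde f$, we see that every point of $S$ lies on an unbounded path in $S$.

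\subsection*{Density of the preimage}

\begin{lemma}\label{lem:dense}
Let $0<\varepsilon<1$ and $A>0$. There is a ball $B$, of radius $\rho$ say, such that $\mu(B)\ge A$, $\mu(5B)\le2\cdot5^n\mu(B)$, and $S$ meets every ball of radius $\varepsilon\rho$ centered in $3B$.
\end{lemma}

\begin{proof}
Put $n'=n/(n-1)$. Because of its growth, $\Gamma$ satisfies the Sobolev inequality $\|u\|_{\ell^{n'}}\le C\|\nabla u\|_{\ell^1}$ for finitely supported functions \cite{CS}. This transfers to $\tilde D$ as follows. Let $P\subset\tilde D$ be a compact connected Lipschitz domain whose translates cover $\tilde D$, and let $u_\gamma$ be the mean of a compactly supported $u\in W^{1,1}(\tilde D)$ over $\gamma P$. Local Sobolev--Poincar\'e inequalities give
\[
\sum_\gamma\|u-u_\gamma\|_{L^{n'}(\gamma P)}+\sum_{\gamma,s}|u_\gamma-u_{\gamma s}|\le C\int_{\tilde D}|\nabla u|,
\]
where $s$ runs over a finite generating set. Hence $\|u\|_{L^{n'}(\tilde D)}\le C\|\nabla u\|_{L^1(\tilde D)}$.

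Let $B$ be any ball and let $\rho$ be its radius. Take $\phi\ge0$ supported in $2B$, with $\phi=1$ on $B$ and $|\nabla\phi|\le2/\rho$. The function $\tilde f_*\phi$ dominates the multiplicity of $\tilde f|_B$, which is an integer. With $w=\mathbf 1_S\|Df\|$, inequality \eqref{eq:push1} yields
\[
\int_Bw^n\le K\mu(B)\le K\int_{\tilde D}(\tilde f_*\phi)^{n'}\le C\Bigl(\frac1\rho\int_{2B}w^{n-1}\Bigr)^{n'}.
\]
This is a weak reverse H\"older inequality. By Gehring's lemma \cite[Chapter V]{Gi} and a covering argument, there is $p>n$ such that
\begin{equation}\label{eq:gehring}
\Bigl(\frac1{|B|}\int_{\frac32B}w^p\Bigr)^{1/p}\le C\Bigl(\frac{\mu(2B)}{|B|}\Bigr)^{1/n}
\end{equation}
for all balls $B$. If $\mu(\R^n)$ were finite, large balls in \eqref{eq:gehring} would give $w=0$. So $\mu(\R^n)=\infty$.

Rickman's Hunting Lemma \cite[Lemma 2.1]{BP} applies to every atomless, locally finite Borel measure of infinite mass on $\R^n$. It gives balls $B_j$ with $j\le\mu(2B_j)\le C\mu(B_j)$. Move $B_j$ to the unit ball by a similarity and divide the transported measure by $\mu(B_j)$. By \eqref{eq:gehring}, the resulting densities are bounded in $L^{p/n}(B^n(0,3/2))$. A subsequence converges weakly to a function $\varrho\ge0$ whose integral over the unit ball is $1$.

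Let $x_0$ be a Lebesgue point of $\varrho$ in the unit ball with $\varrho(x_0)>0$. For small $s>0$, we have
\[
\int_{B(x_0,5s)}\varrho<2\cdot5^n\int_{B(x_0,s)}\varrho,
\]
and $\varrho$ has positive integral over every ball of radius $\varepsilon s/2$ centered in $B(x_0,3s)$. Fix such an $s$ and a finite $(\varepsilon s/2)$-net in $B(x_0,3s)$. The displayed inequality and the positivity at the points of the net persist for the $j$th density when $j$ is large. Since $\mu(B_j)\to\infty$, the ball corresponding to $B(x_0,s)$ has all the required properties for large $j$.
\end{proof}

\subsection*{Holes in the preimage}

The next lemma is where we use that $N$ is open.

\begin{lemma}\label{lem:holes}
There are $0<\varepsilon<1$ and $A>0$ with the following property. If a ball $B$ of radius $\rho$ satisfies $\mu(B)\ge A$ and $\mu(5B)\le2\cdot5^n\mu(B)$, then some ball of radius $\varepsilon\rho$ centered in $3B$ misses $S$.
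\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(N)$ with $0\le\chi\le1$ and $\chi=1$ on $D$. Fix a proper ray outside the support of $\chi$, and a small ball $U$ around its initial point which also avoids this support. Let $D'$ be a compact connected smooth domain containing $U$ and the support of $\chi$.

By conformal invariance of the estimates below, we may take $B$ to be the unit ball. Choose $0\le\phi_1\le\phi_2\le1$ with $\phi_1\in C_0^\infty(2B)$, $\phi_1=1$ on $B$, $\phi_2\in C_0^\infty(5B)$, and $\phi_2=1$ on $4B$. Put
\[
\psi_i=(f_*(\phi_i^n))^{1/n},\qquad a_i=\Bigl(\frac1{|D|}\int_D\psi_i^n\Bigr)^{1/n}.
\]
Then $\mu(B)/|D|\le a_1^n\le a_2^n\le2\cdot5^na_1^n$. By \eqref{eq:pushn} and the Poincar\'e inequality on $D'$,
\begin{equation}\label{eq:poincare}
\int_N|\nabla\psi_i|^n+\int_{D'}|\psi_i-a_i|^n\le C .
\end{equation}
Set $a=a_1/2$ and
\[
u_0=\min\{a,\ \psi_1,\ (2a_2-\psi_2)_+\},\qquad u=\max\{u_0,\ a\chi\},\qquad v=u\circ f .
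\]
The function $v$ is continuous, belongs to $W^{1,n}_\loc$, and equals $a$ on $S$.

We first bound the energy of $v$. Almost everywhere, $\nabla u_0$ vanishes unless $\psi_2\le2a_2$. The set where $u\ne u_0$ lies in
\[
E=D'\cap\bigl(\{\psi_1<a_1/2\}\cup\{\psi_2>3a_2/2\}\bigr).
\]
By \eqref{eq:poincare}, we have $|E|\le Ca^{-n}$ and therefore $\int_E\psi_2^n\le C$. The multiplicity of $f|_{4B}$ is at most $\psi_2^n$, so
\begin{equation}\label{eq:energy}
\int_{4B}|\nabla v|^n\le K\int_N\psi_2^n|\nabla u|^n
\le Ca_2^n+Ca^n\int_E\psi_2^n\le Ca^n .
\end{equation}

Next we find a path on which $v$ vanishes. If $A$ is large, \eqref{eq:poincare} shows that $\psi_1$ is positive somewhere in $U$. So there is a proper ray outside the support of $\chi$ which starts in $f(2B)$. From its last point in the compact set $f(2\bar B)$ onward, both $\psi_1$ and $\chi$ vanish on this ray. A maximal lift of this part is an unbounded path which starts in $2\bar B$ and on which $v=0$.

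Let $q=\lfloor1/(4\varepsilon)\rfloor$, and choose points $x_i$ on this path with $|x_i|=2+4i\varepsilon$ for $0\le i<q$. The balls $B(x_i,2\varepsilon)$ are disjoint and lie in $4B$. Suppose that $S$ meets every $B(x_i,\varepsilon)$. Each point of $S$ lies on an unbounded path in $S$, so $v$ takes both values $0$ and $a$ on every sphere $\partial B(x_i,t)$ with $\varepsilon<t<2\varepsilon$. The Sobolev embedding on spheres gives
\[
a^n\le Ct\int_{\partial B(x_i,t)}|\nabla v|^n
\]
for almost every such $t$. Integrating in $t$ and summing over $i$, we obtain $\int_{4B}|\nabla v|^n\ge qa^n/C$. For small $\varepsilon$ this contradicts \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Take $\varepsilon$ and $A$ from Lemma~\ref{lem:holes}. The ball provided by Lemma~\ref{lem:dense} for these constants contradicts Lemma~\ref{lem:holes}.
\end{proof}

\section{Examples and applications}\label{sec:examples}

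\subsection*{Fundamental groups and de Rham algebras}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For open manifolds, necessity follows from Theorem~\ref{thm:growth}. For closed manifolds, the fundamental group is virtually $\Z^k$ with $k\le n$, by the theorems of Varopoulos and Manin--Prywes quoted in the introduction.

Conversely, a group of polynomial growth is virtually nilpotent, so it has a torsion-free subgroup of finite index. Theorem~\ref{thm:main} applies to this subgroup if the order is at most $n-1$. The group $\Z^n$ is realized by the flat torus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
A torsion-free nilpotent group of step $s\ge2$ is not virtually abelian, so $N$ must be open. Its Lie algebra has at least two basis vectors of weight $1$ and at least one of each weight $2,\dots,s$. Hence $Q\ge1+s(s+1)/2$. Equality holds for the Lie algebra with basis $X_1,\dots,X_{s+1}$ and non-zero brackets $[X_1,X_i]=X_{i+1}$, $2\le i\le s$. Its structure constants are rational, so the corresponding group has a lattice. The first claim now follows from Theorem~\ref{thm:main}.

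The manifold $N=(\Gamma\backslash G)\times\R^m$ constructed for this lattice has $H^*_\dR(N)=H^*(\fg)$, by Nomizu's theorem \cite{No}. The classes $[\theta_1]$ and $[\theta_2]$ are linearly independent, and their product vanishes because $\theta_1\wedge\theta_2=-d\theta_3$. In an exterior algebra, two independent elements of degree one have non-zero product. So no embedding exists.
\end{proof}

\subsection*{Snowflakes of Carnot groups}

\begin{proof}[Proof of Corollary~\ref{cor:snow}]
Choose a basis adapted to the stratification and put $\alpha=1/\beta$, so that $1<\alpha<n/Q$. Let $d_\alpha$ be the distance of $\gamma_\alpha$. We claim that
\begin{equation}\label{eq:core}
d_\alpha\bigl((p,0),(q,0)\bigr)\asymp d_c(p,q)^\beta
\end{equation}
whenever $d_c(p,q)$ is sufficiently large.

For the upper bound, move radially to $|y|=R=d_c(p,q)^\beta$, follow a horizontal geodesic of $G$ at this value of $y$, and return. The middle part has length at most $CR^{1-\alpha}d_c(p,q)=CR$.

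For the lower bound, consider a path of length $\lambda$ joining the two points, and put $R=1+\lambda$. Along the path $1+|y|^2\le R^2$, so $\gamma_\alpha\ge R^2\sum_iR^{-2\alpha w_i}\theta_i^2$. Let $\delta_t$ denote the dilations of $G$. Then $\delta_{R^{-\alpha}}p$ and $\delta_{R^{-\alpha}}q$ are at distance at most $1$ in the metric $\sum_i\theta_i^2$. Hence $d_c(p,q)\le CR^\alpha$, which proves \eqref{eq:core}.

By Theorem~\ref{thm:param}, there is a bi-Lipschitz map $\varphi\colon(G\times\R^m,\gamma_\alpha)\to\R^n$ with $\varphi(1_G,0)=0$. By \eqref{eq:core}, the maps $\iota_t(p)=t^{-\beta}\varphi(\delta_tp,0)$ satisfy
\[
|\iota_t(p)-\iota_t(q)|\asymp d_c(p,q)^\beta\quad\text{whenever }d_c(p,q)\ge C/t,
\]
with constants independent of $t$. Along a sequence $t\to\infty$, they converge on a countable dense subset of $G$. The limit extends to the required embedding.
\end{proof}

\end{document}
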